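# The transportation cost space of the plane has cotype 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transportation cost (Lipschitz-free) space of the Euclidean plane has cotype 2. The same holds, with one universal constant, for every weighted planar graph. This solves a problem posed by Bourgain in 1986. In particular, the Wasserstein space $(\mathcal P_1(\mathbb R^2),W_1)$ does not contain all finite metric spaces with bounded distortion. The proof rests on an inequality for the tangent norms of the $L^2$-Wasserstein space of the plane, with a constant independent of the base density.

## 1. Introduction

Takatsu and Yokota [TY] used the cone structure of $L^2$-Wasserstein spaces to study which Euclidean spaces embed in them isometrically. The broader question is which metric spaces a Wasserstein space over $\mathbb R^d$ contains. For $p>1$, Andoni, Naor and Neiman [ANN] showed that $\mathcal P_p(\mathbb R^3)$ contains the $1/p$-snowflake of every finite metric space almost isometrically. For $p=1$ the question goes back to Bourgain.

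For a metric space $M$, let $\mathcal F(M)$ be the completion of the finitely supported signed measures of total mass zero in the norm
$$\|\mu\|=\sup\{\mu(f):\operatorname{Lip}f\le1\}.$$
By Kantorovich–Rubinstein duality, $\mathcal P_1(M)$ embeds isometrically in $\mathcal F(M)$.

Bourgain [B2] proved that the spaces $\mathcal F(\{0,1\}^k)$ contain $\ell_\infty^n$ uniformly, and he asked whether $\mathcal F(\mathbb R^2)$ has finite cotype. Equivalently, he asked whether $\mathcal P_1(\mathbb R^2)$ fails to contain all finite metric spaces with bounded distortion; see [ANN]. The problem is recorded as open in [DKOS] (September 2026). The closest known results are these.

* $\mathcal F(\mathbb R^2)$ does not embed in $L_1$ (Naor–Schechtman [NS], building on Kislyakov; see [GO, GORY] for recent quantitative results). So it cannot inherit cotype from $L_1$.
* $\mathcal F(\mathbb R^d)$ is weakly sequentially complete, and so does not contain $c_0$ [CDW].
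* The transportation cost spaces of diamond graphs have cotype 2 uniformly (Dilworth–Kutzarova–Ostrovskii–Speckhofer [DKOS]).
* Free spaces over snowflaked metrics have finite cotype (Cheng–Liu [CL]).

We solve Bourgain's problem with the best possible exponent. Throughout, $\varepsilon$ is uniform on $\{\pm1\}^n$. The letter $C$ and the symbol $\lesssim$ denote universal constants unless stated otherwise.

**Theorem 1.** *Let $M$ be $\mathbb R^2$, or a finite connected planar graph with positive edge lengths and its shortest-path metric. For all $\mu_1,\dots,\mu_n\in\mathcal F(M)$ and every 1-Lipschitz map $f:M\to\ell_2^n$,*
$$\sum_i\mu_i(f_i)\le C\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|.\tag{1}$$
*In particular $\mathcal F(M)$ has cotype 2:*
$$\Big(\sum_i\|\mu_i\|^2\Big)^{1/2}\le C\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|.$$

**Corollary 2.**

(a) *For arbitrarily large $N$ there is an $N$-point metric space that needs distortion $\gtrsim\sqrt{\log N/\log\log N}$ to embed in $\mathcal P_1(\mathbb R^2)$.*

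(b) *The dual of $C^1([0,1]^2)$ has cotype 2.*

(c) *$\mathcal F(\mathbb R^2)$ satisfies Grothendieck's theorem: every bounded operator from it to $\ell_2$ is 1-summing.*

These results follow from a weighted inequality. For a positive function $w$ put
$$\|\mu\|_w=\sup\Big\{\mu(u):u\in C_c^\infty(\mathbb R^2),\ \int w|\nabla u|^2\le1\Big\}.$$
This is Otto's formula for the tangent norm of the $L^2$-Wasserstein space at the density $w$.

**Theorem 3.** *Let $w>0$ be smooth on $\mathbb R^2$ and constant outside a compact set. Suppose that $B_\varepsilon\in L_2(\mathbb R^2;\mathbb R^2)$ and $-\operatorname{div}B_\varepsilon=\sum_i\varepsilon_i\mu_i$ for every $\varepsilon$. Then*
$$\sum_i\|\mu_i\|_w^2\le C\int\frac{(\mathbb E|B_\varepsilon|)^2}{w}.$$

With $\mathbb E|B_\varepsilon|^2$ on the right the inequality is trivial. Its content is that the first moment suffices, with no doubling or Muckenhoupt condition on $w$.

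The proof is two-dimensional. It does not decide the cotype of $\mathcal F(\mathbb R^d)$ for $d\ge3$, nor the snowflake universality of $\mathcal P_2(\mathbb R^2)$.

**Method and credits.** For each weight we build a family of bump functions (§§2–3). We show that $\|\mu\|_w$ is controlled by the values of $\mu$ on these bumps (§4). For a random vector field, we then bound these values in $L_{1/3}$ of the probability space (§§5–6). Khintchine's inequality finishes the proof.

Combining a weight, an exponent below 1 and Khintchine's inequality is Bourgain's strategy for $L_1/H^1$ [B1]; see also [BD, DKOS]. Our coordinates are a continuous form of the square tilings of [BSST], and their univalence is as in [AN]. The critical radius of §3 is modelled on Shen's [Sh]. The algebraic device in Lemma 8 adapts an idea of Culiuc and Treil [CT].

## 2. Harmonic coordinates

By homogeneity, assume $w=1$ outside a compact set. For $\zeta\in\mathbb C\setminus\{0\}$, the equation
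$$\bar\partial\Phi=\tfrac{1-w}{1+w}\,\overline{\partial\Phi}$$
has a unique $W^{1,2}_{\rm loc}$ solution $\Phi_\zeta(z)=\zeta z+O(1/z)$. It is given by the Neumann series for the Beurling transform and depends $\mathbb R$-linearly on $\zeta$. It is a homeomorphism, because $\Phi_\zeta/\zeta$ is the principal solution of an ordinary Beltrami equation [AIM, Theorem 5.3.2].

The equation says that $\nabla\operatorname{Im}\Phi=w\nabla^\perp\operatorname{Re}\Phi$. So $u=\operatorname{Re}\Phi_\zeta$ is a smooth solution of $\operatorname{div}(w\nabla u)=0$. It has no critical point: its level set would branch there [HW], whereas its level sets are homeomorphic to lines.

Put $x+is=\Phi_1$ and $y=\operatorname{Re}\Phi_{-i}$. Then $(x,s)$ is a smooth global coordinate system with Jacobian $w|\nabla x|^2$. No nonzero linear combination of $x$ and $y$ has a critical point. Hence $y_s$ never vanishes. Since $y_s\to1$ at infinity,
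$$y_s>0.$$

Until §7 we work in the $(x,s)$-plane with the measure $dx\,ds$. Write $\kappa$ for $w$ in these coordinates, and set
$$Du=(u_x,\kappa u_s),\qquad \mathcal E(u,v)=\langle Du,Dv\rangle,\qquad \mathcal Lu=u_{xx}+(\kappa^2u_s)_s.$$
Then $\mathcal E(u):=\mathcal E(u,u)$ equals the original energy $\int w|\nabla u|^2$, and $\mathcal Lx=\mathcal Ly=0$.

A field $B$ in the original plane corresponds to a field $V$ with $\int B\cdot\nabla u=\langle V,Du\rangle$ and $|V|=|B|/(w|\nabla x|)$. Thus
$$\int\frac{(\mathbb E|B_\varepsilon|)^2}{w}=\iint(\mathbb E|V_\varepsilon|)^2\,dx\,ds.\tag{2}$$

Since $\mathcal Ly=0$, there is a smooth function $H$ with
$$H_s=y,\qquad H_{xx}=-\kappa^2y_s.$$
So **$H$ is concave in $x$ and convex in $s$**. This is the source of the uniform estimates below. The functions $\kappa$ and $y_s$ lie between positive constants depending on $w$, but we use this only qualitatively.

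A vector field is called *affine* on a set if it is a constant linear combination of $Dx$ and $Dy$ there.

## 3. Zones and bumps

For an interval $I$, let $cI$ be the concentric interval $c$ times as long. Let $\psi(t)=(1-|t|)_+$.

A *window of level $k\in\mathbb Z$* is an interval $W=[x_W-\ell,x_W+\ell]$ with $\ell=2^{-k}$ and $x_W\in\frac{\ell}{100}\mathbb Z$. Fix $0\le\theta\in C_c^\infty(-1,1)$ whose integer translates sum to 1, and put $\theta_W(x)=\theta(100(x-x_W)/\ell)$. At each level the $\theta_W$ sum to 1, and the windows have bounded overlap.

Fix a window $W$ and define
$$F(s)=2H(x_W,s)-H(x_W-\ell,s)-H(x_W+\ell,s)=\int(\ell-|x-x_W|)_+\kappa^2y_s\,dx,$$
$$g(x;s,\sigma)=H(x,s+\sigma)+H(x,s-\sigma)-2H(x,s)=\int(\sigma-|t-s|)_+\,y_s(x,t)\,dt.$$
Both are positive. Put $G(s,\sigma)=\max_{x\in W}g(x;s,\sigma)$. For smooth $u$ put
$$\bar u(s)=\frac1{F(s)}\int(\ell-|x-x_W|)_+\kappa^2y_s\,u\,dx,\qquad e_u(s)=\int_W|Du|^2dx.$$
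Since $\bar u(s)$ is an average of $u(\cdot,s)$,
$$|u(x,s)-\bar u(s)|^2\le2\ell\,e_u(s)\qquad(x\in W).\tag{3}$$

To *normalize at $(s_0,\sigma)$* means to do three things:

* rescale $W\times[s_0-\sigma,s_0+\sigma]$ to $[-1,1]^2$, replacing $\kappa$ by $\kappa\ell/\sigma$;
* divide $H$ by $F(s_0)$;
* subtract from $H$ a function $a+bx+cs+dxs$.

This preserves the equations of §2, the averages $\bar u$ and the class of affine fields. Original energies are $\sigma/\ell$ times normalized energies.

**Lemma 4.** *Suppose $G(s_0,\sigma)\le KF(s_0)$. There is a normalization at $(s_0,\sigma)$ in which the following hold, with constants depending only on $K$.*

(a) *On $[-1,1]^2$ we have $0\le H(x,0)\le1$ and $|H|\lesssim1$. Also $|y|\lesssim1$ for $|x|\le1$, $|s|\le\frac34$. For $|s|\le1$,*
$$\sup_{|x|\le1/2}|H_x|+\int_{|x|\le1/2}|H_{xx}|\,dx\lesssim1.$$

(b) $\iint_{|s|\le1/2}\psi(x)|Dy|^2\lesssim1$.

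(c) *There is $c\in(0,\frac12]$ such that $\frac12\le F\le2$ on $[-c,c]$, and $(\int_A|\bar u'|)^2\lesssim\int_Ae_u$ for every measurable $A\subset[-c,c]$.*

*Proof.* (a) Choose the subtracted function so that $H(\pm1,0)=H(\pm1,1)=0$. Concavity and $F(0)=1$ give $0\le H(x,0)\le1$. Hence
$$H(x,1)+H(x,-1)=g(x;0,1)+2H(x,0)\in[0,K+2].$$
Both terms on the left are concave in $x$ and nonnegative at $x=\pm1$. So both lie in $[0,K+2]$. Convexity in $s$ now gives $|H|\le K+2$. The derivative bounds follow from convexity and concavity.

(b) Let $\eta(s)\ge0$ be a cutoff equal to 1 on $[-\frac12,\frac12]$ and supported in $[-\frac34,\frac34]$. Testing $\mathcal Ly=0$ against $\psi(x)\eta(s)y$ gives
$$\iint\psi\eta|Dy|^2=-\iint\psi'\eta\,\partial_x(y^2/2)-\iint\psi\eta'y\,\kappa^2y_s.$$
The first term is bounded after integration in $x$. The second is $\lesssim\int|\eta'|F\lesssim1$.

(c) By (a), $F'$ is bounded for $|s|\le\frac34$. This gives $c$. Differentiating $F\bar u$ and using $(\kappa^2y_s)_s=-y_{xx}$, we obtain
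$$F\bar u'=\int\psi(x)\,Dy\cdot Du\,dx+\int\psi'(x)\,y_x(u-\bar u)\,dx.$$
Integrate the last term by parts on $[-1,0]$ and on $[0,1]$. By (3) and the bound on $y$, it is $O(e_u^{1/2})$. Thus on $[-c,c]$,
$$|\bar u'|^2\lesssim\Big(1+\int\psi|Dy|^2dx\Big)e_u.$$
Now use (b) and Cauchy–Schwarz. ∎

In the original coordinates, the last estimate in (c) reads $(\int_A|\bar u'|)^2\lesssim(\ell/\sigma)\int_Ae_u$.

### Zones

Define the *critical radius* $\sigma(s)=\sigma_W(s)$ by
$$G(s,\sigma(s))=12F(s).$$
Since $G$ is strictly increasing in its second argument, $\sigma(\cdot)$ is well defined and continuous. It lies between positive constants depending on $w$ and $\ell$.

Call $s$ *stable* if
$$\sigma(t)\ge\sigma(s)-|t-s|/100\quad\text{for all }t.$$
For any $s$, a minimizer $s^*$ of $t\mapsto\sigma(t)+|t-s|/100$ is stable, and $\sigma(s^*)+|s^*-s|/100\le\sigma(s)$.

Choose a maximal family of stable points $s_i$ such that the intervals $4Z_i$ are disjoint, where
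$$\sigma_i=\sigma(s_i),\qquad Z_i=[s_i-\sigma_i,s_i+\sigma_i].$$
The $Z_i$ are the *zones* of $W$. Every stable $s^*$ satisfies $|s^*-s_i|\le4(\sigma(s^*)+\sigma_i)$ for some $i$. Stability of $s_i$ then gives $\sigma_i\le2\sigma(s^*)$. Consequently
$$\rho(s):=\min_i(\sigma_i+|s-s_i|)\le100\,\sigma(s).\tag{4}$$

Index the $s_i$ increasingly by $\mathbb Z$. Put $m_i=(s_i+s_{i+1})/2$ and $\Omega_i=[m_{i-1},m_i]$. Disjointness of the $4Z_i$ gives $Z_i\subset\Omega_i$ and
$$\rho(s)\ge\tfrac12(\sigma_i+|s-s_i|)\qquad(s\in\Omega_i).\tag{5}$$

For $x\in\frac12W$ define
$$\chi_i(x,s)=\frac1{g(x;s_i,\sigma_i)}\int_{-\infty}^s(\sigma_i-|t-s_i|)_+\,y_s(x,t)\,dt.$$
This function equals 0 below $Z_i$, equals 1 above $Z_i$, and increases in $s$.

**Lemma 5.** *Write $Z=Z_i$, $\sigma=\sigma_i$ and $\chi=\chi_i$.*

(a) $\iint_{\frac12W\times\mathbb R}|D\chi|^2\lesssim\sigma/\ell$.

(b) *For smooth $v$,*
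$$\Big|\iint\theta_Wv\,\mathcal L\chi\Big|\lesssim\Big(\frac\sigma\ell\Big)^{1/2}\Big(\frac1\ell\int_Z\sup_{x\in W}|v|^2\,ds\Big)^{1/2}.$$

(c) *Let $\tau\le1$. Take disjoint axis-parallel rectangles in $\frac12W\times3Z$, each of width at most $\tau\ell$ and height at most $\tau\sigma$. On their union, $D(\theta_W\chi)$ is within squared $L_2$ distance $O(\tau\sigma/\ell)$ of a field that is affine on each rectangle. The same holds for $D(\theta_W(1-\chi))$.*

(d) *There is a universal integer $L\ge2$ with the following property. If $W'\subset\frac12W$ is a window of level at least $k+L$, then $\sigma_{W'}(t)\le\sigma/100$ for some $t\in Z$.*

*Proof.* By stability, $\sigma(t)\ge\sigma/2$ on $4Z$. Apply Lemma 4 at $(t,\sigma/2)$ with $K=12$. On $|s-t|\le c\sigma/2$, the function $F$ stays within a factor 2 of $F(t)$, and each $y(x,\cdot)$ changes by $O(F(t)/\sigma)$. Chaining boundedly many such intervals gives $G(s_i,4\sigma)\lesssim F(s_i)$.

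So Lemma 4 applies at $(s_i,4\sigma)$. Rescale so that $W=Z=[-1,1]$ and $F(0)=1$. The bounds of Lemma 4(a) then hold for $|s|\le3$, and
$$\iint_{|x|\le1/2,\ |s|\le2}|Dy|^2\lesssim1.$$

Write $g(x)=g(x;0,1)$. The function $g+2H(\cdot,0)$ is concave and nonnegative on $[-1,1]$, and its maximum is at least 12. It is therefore at least 3 on $[-\frac12,\frac12]$. On that interval, to which we now restrict $x$,
$$1\le g\lesssim1,\qquad|g'|\lesssim1,\qquad\int|g''|\lesssim1.$$
We have $\chi=p/g$, where
$$p=\psi(s)y-h,\qquad h(x,s)=\int_{-\infty}^s\psi'(t)y(x,t)\,dt.$$
For each $s$, the function $h(\cdot,s)$ is a combination, with bounded coefficients, of at most three functions $H(\cdot,t)$ with $|t|\le1$. Hence $|h_x|+\int|h_{xx}|dx\lesssim1$. Direct computation gives
$$Dp=\psi(s)Dy-h_xDx,\qquad\mathcal Lp=-\psi'(s)H_{xx}-h_{xx}.$$

The first identity proves (a). The second gives
$$\int_{|x|\le1/2}|\mathcal L\chi|\,dx\lesssim1+\Big(\int_{|x|\le1/2}y_x^2\,dx\Big)^{1/2}\qquad(|s|\le1).$$
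The right side is bounded in $L_2(ds)$, and $\mathcal L\chi$ vanishes for $|s|>1$. This proves (b).

For (c), put $\Theta=\theta_W/g$. Then
$$D(\theta_W\chi)=\alpha Dy+\beta Dx,\qquad\alpha=\Theta\psi(s),\quad\beta=\Theta'p-\Theta h_x.$$
The function $\alpha$ is $O(1)$-Lipschitz and vanishes for $|s|\ge1$. Replacing it by its mean on each rectangle costs $O(\tau^2)$ in squared norm.

The function $\beta$ is bounded. Its derivatives
$$\beta_x=\Theta''p+\Theta'(\psi y_x-2h_x)-\Theta h_{xx},\qquad\beta_s=\Theta'\psi y_s-\Theta\psi'y_x$$
are bounded in $L_1([-\frac12,\frac12]\times[-3,3])$. By the $L_1$ Poincaré inequality on rectangles, replacing $\beta$ by its means costs $O(\tau)$ in $L_1$, and hence in squared $L_2$ norm. The field $D\theta_W$ is approximated in the same way, which gives the statement for $1-\chi$.

For (d), the bound on $H_x$ gives $F_{W'}(t)\lesssim2^{-L}$ for $|t|\le1$. At $x'=x_{W'}$ we have $y(x',1)-y(x',-1)\ge g(x')\ge1$. So $y(x',\cdot)$ increases by at least $1/200$ on some subinterval of $[-1,1]$ of length $1/100$. At its centre $t$ we get $g(x';t,1/100)\ge200^{-2}$. This exceeds $12F_{W'}(t)$ if $L$ is large. ∎

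### Bumps

For $a=(W,i)$ define the *bump*
$$\varphi_a=\theta_W(\chi_i-\chi_{i+1}),\qquad N_a=\frac{s_{i+1}-s_i}{\ell}.$$
We call $Z_i$ and $Z_{i+1}$ the zones of $a$. Each bump is Lipschitz with compact support. The bumps of one level have bounded overlap and sum to 1.

Put $\|u\|_{(k)}^2=\mathcal E(u)+4^k\|u\|_{L_2}^2$. By Lemma 5(a), a bump of level $k$ satisfies $\|\varphi_a\|_{(k)}^2\lesssim N_a$.

## 4. The bumps control the dual norm

Define
$$S_ku=\sum_{a=(W,i)\text{ of level }k}c_a\varphi_a,\qquad c_a=\bar u(m_i),$$
where $\bar u$ and $m_i$ refer to the window $W$.

**Lemma 6.** *For $u,v\in H^1(\mathbb R^2)$ and $j\ge0$,*
$$\sum_ac_a^2N_a\lesssim\|u\|_{(k)}^2,\tag{6}$$
$$\|u-S_ku\|_{(k)}^2\lesssim\mathcal E(u),\tag{7}$$
$$|\mathcal E(S_ku,v)|\lesssim2^{-j/2}\,\mathcal E(u)^{1/2}\,\|v\|_{(k+j)}.\tag{8}$$

*Proof.* It suffices to treat $u,v\in C_c^\infty$, since (6) then extends $S_k$ by continuity.

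Fix $W$. Divide $[s_i,m_i]$ into the sets
$$A_l=\{s:2^l\sigma_i\le\sigma_i+s-s_i<2^{l+1}\sigma_i\},\qquad l\ge0.$$
By (4) and (5), $\sigma(s)\gtrsim2^l\sigma_i$ on $A_l$. Put $o_l=\int_{A_l}|\bar u'|$. Boundedly many applications of Lemma 4(c) give
$$2^l\sigma_io_l^2\lesssim\ell\int_{A_l}e_u.$$
On $A_l$ we have $|\bar u-\bar u(m_i)|\le\sum_{l'\ge l}o_{l'}$. The discrete Hardy inequality $\sum_l2^l(\sum_{l'\ge l}o_{l'})^2\lesssim\sum_l2^lo_l^2$ now yields
$$\sigma_i|\bar u(s_i)-\bar u(m_i)|^2+\int_{s_i}^{m_i}|\bar u-\bar u(m_i)|^2\lesssim\ell\int_{s_i}^{m_i}e_u.\tag{9}$$
The same holds on $[m_{i-1},s_i]$, with $m_{i-1}$ in place of $m_i$. Together with (3), this proves (6).

Write $S_ku=\sum_W\theta_Wu_W$, where on $\Omega_i$
$$u_W=\bar u(m_{i-1})+b_i\chi_i,\qquad b_i=\bar u(m_i)-\bar u(m_{i-1}).$$
By (3), (9) and Lemma 5(a),
$$\sum_i\frac{\sigma_i}\ell b_i^2+\iint_{\frac12W\times\mathbb R}\big(|Du_W|^2+\ell^{-2}|u-u_W|^2\big)\lesssim\iint_{W\times\mathbb R}|Du|^2.\tag{10}$$
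Since $u-S_ku=\sum_W\theta_W(u-u_W)$, this proves (7).

Because $\sum_W\theta_W''=0$,
$$\mathcal LS_ku=\sum_W\big(\theta_W''(u_W-u)+2\theta_W'\partial_xu_W\big)+\sum_{W,i}b_i\theta_W\mathcal L\chi_i.$$
By (10), the first sum has $L_2$ norm $\lesssim2^k\mathcal E(u)^{1/2}$. Its pairing with $v$ is thus $\lesssim2^{-j}\mathcal E(u)^{1/2}\|v\|_{(k+j)}$.

For the second sum, use Lemma 5(b), Cauchy–Schwarz, (10), and the one-dimensional inequality
$$\ell^{-1}\sup_{x\in W}|v|^2\lesssim2^{-j}\int_W(v_x^2+4^{k+j}v^2)\,dx.$$
This proves (8). ∎

**Proposition 7.** *For every field $V\in L_2$ and every $u\in H^1$,*
$$\langle V,Du\rangle^2\lesssim\mathcal E(u)\sum_a\frac{\langle V,D\varphi_a\rangle^2}{N_a}.$$

*Proof.* Write $\mu(u)=\langle V,Du\rangle$, and let $\gamma_k^2$ be the part of the sum coming from level $k$. By (6), $|\mu(S_ku)|\lesssim\gamma_k\|u\|_{(k)}$.

Say that $u$ is *$(k,A)$-regular* if $\mathcal E(u)\le A^2$ and
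$$|\mathcal E(u,v)|\le A2^{-j/2}\|v\|_{(k+j)}\qquad\text{for all }v\text{ and all }j\ge0.$$
Given such a $u$ and a large integer $q$, put
$$v_i=u-S_{k+iq}u\quad(1\le i\le q),\qquad u'=\frac1q\sum_{i=1}^qv_i.$$
By (7), $\|v_i\|_{(k+iq)}\lesssim A$. By (8) and regularity,
$$|\mathcal E(v_i,v)|\lesssim A2^{-j/2}\|v\|_{(k+iq+j)}.$$
In particular $|\mathcal E(v_i,v_{i'})|\lesssim2^{-q/2}A^2$ for $i\ne i'$. With $k'=k+q^2+q$, we obtain
$$\mathcal E(u')\lesssim(q^{-1}+2^{-q/2})A^2,\qquad|\mathcal E(u',v)|\lesssim2^{-q/2}A\,2^{-j/2}\|v\|_{(k'+j)}.$$

Fix a universal $q$ so large that $u'$ is $(k',A/2)$-regular. Then also
$$\|u'\|_{(k')}\lesssim A,\qquad|\mu(u-u')|\lesssim\|u\|_{(k)}\sum_{k<l\le k'}\gamma_l.$$
Iterate this step. The remainders tend to zero in energy, so for a universal $\delta>0$,
$$|\mu(u)|\lesssim(A+\|u\|_{(k)})\sum_{j\ge0}2^{-\delta j}\gamma_{k+j}.\tag{11}$$

Now let $u\in H^1$ be arbitrary. Let $u_k$ be its spectral component, for the self-adjoint operator $-\mathcal L$ on $L_2(dx\,ds)$, in the interval $[4^k,4^{k+1})$. Then $\sum_k\mathcal E(u_k)=\mathcal E(u)$ and $\|u_k\|_{(k)}^2\le2\mathcal E(u_k)$. Also $\|\mathcal Lu_k\|_{L_2}\le2^{k+1}\mathcal E(u_k)^{1/2}$, so $u_k$ is $(k,2\mathcal E(u_k)^{1/2})$-regular. Sum (11) over the $u_k$ and apply Cauchy–Schwarz. ∎

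## 5. A martingale lemma

In this section and the next, $V$ is an arbitrary random $L_2$ field on a finite probability space. Put
$$\Lambda^2=\iint(\mathbb E|V|)^2,\qquad[X]=\big(\mathbb E|X|^{1/3}\big)^3.$$
The quantity $[\,\cdot\,]^{1/3}$ is subadditive. Hence Hölder's inequality gives
$$\Big[\sum_{j\ge0}X_j\Big]^2\lesssim\sum_{j\ge0}2^{j/2}[X_j]^2.\tag{12}$$

Let $\mathcal P_0,\mathcal P_1,\dots$ be successively finer partitions of the plane into rectangles. Let $e$ be either the pair $(Dx,Dy)$ or the single field $Dx$. Let $\mathcal H_n$ be the space of $L_2$ fields that have the form $\xi\cdot e$, with $\xi$ constant, on each cell of $\mathcal P_n$. Let $P_n$ be the orthogonal projection onto $\mathcal H_n$.

**Lemma 8.** *Let $(d_a)$ be a finite family of nonzero deterministic $L_2$ fields. Suppose $d_a$ vanishes outside a set $E_a$ contained in a cell $Q_a\in\mathcal P_{n_a}$.*

(a) *Fix $j\ge1$ and suppose $d_a\in\mathcal H_{n_a+j}$ for all $a$. Suppose that for each $n$, the sets $E_a$ with $n_a=n$ have overlap at most $K$. Then*
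$$\sum_a\frac{[\langle V-P_{n_a}V,d_a\rangle]^2}{\|d_a\|_{L_2}^2}\lesssim Kj\Lambda^2.$$

(b) *Let $e=(Dx,Dy)$, and suppose $\sum_a\langle Y,d_a\rangle^2\le\|Y\|_{L_2}^2$ for every field $Y$. Then*
$$\sum_a[\langle P_{n_a}V,d_a\rangle]^2\lesssim\Lambda^2.$$

*Proof.* Put $\omega=|V|/\mathbb E|V|$, with $0/0=0$. Then $\mathbb E\omega\le1$, and for $\lambda>0$,
$$\mathbb E\iint\frac{|V|^2}{\lambda+\omega}\le\Lambda^2.\tag{13}$$

For a cell $Q$, let $T_Q$ and $U_Q$ be the Gram matrices of $e$ on $Q$ with weights $1$ and $\omega$ respectively. The matrix $T_Q$ is invertible because $y_s>0$. Let $v_Q$ be the vector of inner products of $V$ with $e$ on $Q$. For $\lambda=1,2,3$ put
$$\xi_Q=T_Q^{-1}v_Q,\qquad\xi_Q^\lambda=(\lambda T_Q+U_Q)^{-1}v_Q=(\lambda+M_Q)^{-1}\xi_Q,$$
where $M_Q=T_Q^{-1}U_Q$. Thus $P_nV=\xi_Q\cdot e$ on $Q\in\mathcal P_n$. The eigenvalues of $M_Q$ are nonnegative, and $r_Q=1+\operatorname{tr}M_Q$ satisfies $\mathbb Er_Q\le3$.

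Let $\pi$ be the characteristic polynomial of $M_Q$, squared if $M_Q$ is $1\times1$. Expand in partial fractions:
$$\frac{\pi(t)}{(t+1)(t+2)(t+3)}=\sum_{\lambda=1}^3\frac{\alpha_\lambda}{t+\lambda}.$$
Then $|\alpha_\lambda|\lesssim r_Q^2$. Since $\pi$ is a monic quadratic and $\pi(M_Q)=0$,
$$\sum_\lambda\alpha_\lambda=1,\qquad\sum_\lambda\alpha_\lambda\xi_Q^\lambda=0,\qquad\sum_\lambda\lambda\alpha_\lambda\xi_Q^\lambda=\xi_Q.\tag{14}$$

(a) Let $Y_n^\lambda$ equal $\xi_Q^\lambda\cdot e$ on each $Q\in\mathcal P_n$. This is the orthogonal projection of $V/(\lambda+\omega)$ onto $\mathcal H_n$ for the weight $\lambda+\omega$. The spaces $\mathcal H_n$ increase, so orthogonality and (13) give
$$\mathbb E\sum_n\iint(\lambda+\omega)|Y_{n+j}^\lambda-Y_n^\lambda|^2\le j\Lambda^2.\tag{15}$$

For any cell $R\subset Q$, the relations (14) give
$$v_R-T_R\xi_Q=\sum_\lambda\alpha_\lambda(\lambda T_R+U_R)(\xi_R^\lambda-\xi_Q^\lambda).$$
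Take $Q=Q_a$ and $n=n_a$. Pair this identity with the coefficients of $d_a$ and sum over $R\in\mathcal P_{n+j}$ inside $Q$:
$$\langle V-P_nV,d_a\rangle=\sum_\lambda\alpha_\lambda\iint(\lambda+\omega)(Y_{n+j}^\lambda-Y_n^\lambda)\cdot d_a.$$

Apply Cauchy–Schwarz in space. Then apply Hölder's inequality in probability with exponents $\frac12,2,2$, whose reciprocals sum to 3. The $L_{1/2}$ quasi-norm of $\alpha_\lambda$ is bounded, and $\mathbb E\iint(\lambda+\omega)|d_a|^2\le4\|d_a\|_{L_2}^2$. Therefore
$$\frac{[\langle V-P_nV,d_a\rangle]^2}{\|d_a\|_{L_2}^2}\lesssim\sum_\lambda\mathbb E\iint_{E_a}(\lambda+\omega)|Y_{n+j}^\lambda-Y_n^\lambda|^2.$$
Sum over $a$ and use (15).

(b) Regard cells as labelled by their generation. Let $z_a$ be the vector of inner products of $d_a$ with $e$. For $Q\in\mathcal P_n$ put
$$A_Q=\sum_{n_a=n,\ Q_a=Q}z_az_a^{\mathsf T},\qquad B_Q=\sum_{n_a\ge n,\ Q_a\subset Q}z_az_a^{\mathsf T}.$$
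The hypothesis, applied to $Y=1_Q\,\xi\cdot e$, gives $B_Q\le T_Q$.

Fix $\lambda\in\{1,2,3\}$ and $\tau\in\{1,2\}$. Let $\zeta_Q^{\lambda,\tau}$ attain
$$\Psi_Q=\max_\zeta\big(2\zeta\cdot v_Q-\zeta\cdot(\lambda T_Q+U_Q+\tau B_Q)\zeta\big).$$
Then $0\le\Psi_Q\le\iint_Q|V|^2/(\lambda+\omega)$. Using $\zeta_Q^{\lambda,\tau}$ as a competitor on each child $R$ of $Q$ gives
$$\Psi_Q+\tau\,\zeta_Q^{\lambda,\tau}\cdot A_Q\zeta_Q^{\lambda,\tau}\le\sum_R\Psi_R.$$
Telescoping and (13) yield
$$\mathbb E\sum_a(z_a\cdot\zeta_{Q_a}^{\lambda,\tau})^2\le\Lambda^2.\tag{16}$$

The matrix $X=(\lambda T_Q+U_Q)^{-1}B_Q$ has eigenvalues in $[0,1]$, and $\zeta_Q^{\lambda,\tau}=(1+\tau X)^{-1}\xi_Q^\lambda$. By Cayley–Hamilton,
$$(1+X)(1+2X)=\beta_1(1+2X)+\beta_2(1+X)$$
with universally bounded scalars $\beta_1,\beta_2$. Hence $\xi_Q^\lambda=\beta_1\zeta_Q^{\lambda,1}+\beta_2\zeta_Q^{\lambda,2}$. By (14),
$$|\langle P_{n_a}V,d_a\rangle|=|z_a\cdot\xi_{Q_a}|\lesssim r_{Q_a}^2\sum_{\lambda,\tau}|z_a\cdot\zeta_{Q_a}^{\lambda,\tau}|.$$
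Hölder's inequality and (16) finish the proof. ∎

## 6. Bump coefficients of a random field

**Proposition 9.** $\displaystyle\sum_a\frac{[\langle V,D\varphi_a\rangle]^2}{N_a}\lesssim\Lambda^2$.

*Proof.* It suffices to treat a finite set of bumps. Their supports can have arbitrary eccentricities and can cross each other. We organize them using one tree of rectangles and two filtrations of that tree.

**Step 1: the tree.** Consider the two dyadic grids $\{2^{-k}([0,1)+m+(-1)^kt)\}_{k,m\in\mathbb Z}$, with $t\in\{0,\frac13\}$. Every interval of length less than $2^{-k}/3$ lies in an interval of length $2^{-k}$ from one of them. So for $a=(W,i)$ we can choose grid intervals with
$$J_W\supset\operatorname{supp}\theta_W,\qquad|J_W|=\ell/8,$$
$$I_a\supset[s_i-\sigma_i,\,s_{i+1}+\sigma_{i+1}],\qquad|I_a|\lesssim s_{i+1}-s_i.$$

Split the bumps into boundedly many classes according to the two grids used, the level modulo $L$, and $100x_W/\ell$ modulo 100. Fix one class. Within it, distinct windows have distinct intervals $J_W$. Moreover, if $J_{W'}\subsetneq J_W$, then Lemma 5(d) applies to $W$ and $W'$.

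Tile the plane by congruent grid squares whose side exceeds every $|J_W|$ and $|I_a|$. Call a grid rectangle $J\times I$ inside one of these squares *tall* if either of the following holds:

1. some bump of the class has a window $W$ and a zone $Z$ with $J\subset J_W$, $Z\cap I\ne\emptyset$ and $|Z|\le|I|$;
2. $|J|\le\delta_0|I|$.

Here $\delta_0>0$ is so small that the second alternative never occurs when $J$ contains some $J_W$.

Starting from the squares, bisect $I$ in a tall rectangle and bisect $J$ otherwise. This produces a forest of rectangles, which we call the tree. Along every branch, both sides are bisected infinitely often. Define two sequences of successively finer partitions.

* $\mathcal X_n$ consists of the tree rectangles that are not tall and whose width has been bisected exactly $n$ times.
* $\mathcal P_0$ consists of the squares. To obtain $\mathcal P_{n+1}$, descend from each cell of $\mathcal P_n$ and stop as soon as both sides have been bisected.

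**Step 2: cells of a window.** Fix $a=(W,i)$ in the class. A *$W$-cell* is a tree rectangle $J_W\times I$ that is not tall. The $W$-cells partition $J_W\times\mathbb R$ and belong to a single $\mathcal X_n$. The rectangle $J_W\times I$ is tall whenever $I\supset I_a$. So $J_W\times I_a$ is a union of smaller $W$-cells.

Let $J_W\times I$ be one of these. Its height was last bisected in a tall rectangle $J\times\hat I$ with $J\supset J_W$ and $|\hat I|=2|I|$. The zone responsible for this has radius at most $|I|$. It belongs either to $W$ or to a coarser window to which Lemma 5(d) applies. In both cases there is a point $t$ with
$$\sigma_W(t)\le|I|,\qquad|t-s|\le4|I|\quad\text{for all }s\in I.\tag{17}$$
By (4), and since $\rho$ is 1-Lipschitz,
$$\rho\le104|I|\quad\text{on }I.\tag{18}$$

If $I$ meets a zone $Z$ of $a$, of radius $\sigma$, then
$$\sigma/2\le|I|\le2\sigma.\tag{19}$$
The upper bound holds because the cell is not tall. For the lower bound, (17) and stability give $|I|\ge\sigma-(\sigma+4|I|)/100$.

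Let $Z^*\subset3Z$ be the union of those $I$ that meet $Z$. Call the corresponding $W$-cells *zone cells*. We will need the following fact.

$(*)$ *Two intersecting zone cells of different windows differ in both width and height.*

Indeed, their widths differ, say $J_{W'}\subsetneq J_W$. Suppose they have the same second factor $I$. Let $Z,Z'$ be the two zones, with radii $\sigma,\sigma'$. By (19), $\sigma\le4\sigma'$. Lemma 5(d) gives $t\in Z$ with $\sigma_{W'}(t)\le\sigma'/25$. But $t$ is within $2\sigma+|I|+\sigma'\le11\sigma'$ of the centre of $Z'$. This contradicts stability and proves $(*)$.

**Step 3: splitting a coefficient.** Descend the tree through the rectangles containing $J_W\times I_a$. As long as the second factor contains $I_a$, a rectangle of width $|J_W|$ is tall, so its width is not bisected. We therefore reach a tall rectangle $R_a=J\times I_a$ with $J\supset J_W$.

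Let $n_a$ be the largest $n$ such that $R_a$ lies in a cell of $\mathcal P_n$, and call that cell $Q_a$. For $j\ge1$,
$$\text{every cell of }\mathcal P_{n_a+j}\text{ meeting }R_a\text{ has height at most }2^{-j}|I_a|.\tag{20}$$

Let $\Pi_a$ be the interval between $Z_i^*$ and $Z_{i+1}^*$. Then
$$D\varphi_a=A_a+\sum_ZB_{a,Z},\qquad A_a=\theta_W'(x)1_{\Pi_a}(s)Dx,\qquad B_{a,Z}=1_{J_W\times Z^*}D\varphi_a,$$
where $Z$ runs over the two zones of $a$.

Let $P_n$ be the projections of §5 for $(\mathcal P_n)$ and $e=(Dx,Dy)$. On $Q_a\supset\operatorname{supp}\varphi_a$, the field $P_{n_a}V$ is affine. Since $\mathcal Lx=\mathcal Ly=0$, it is orthogonal to $D\varphi_a$. Hence
$$\langle V,D\varphi_a\rangle=\langle V,A_a\rangle-\langle P_{n_a}V,A_a\rangle+\sum_Z\langle V-P_{n_a}V,B_{a,Z}\rangle.\tag{21}$$
We estimate the three terms separately.

**Step 4: the first term.** The set $J_W\times\Pi_a$ is a union of $W$-cells $J_W\times I$. By (5) and (18), each such $I$ lies within distance $O(|I|)$ of $s_i$ or $s_{i+1}$. So for each $h\ge0$, only $O(1)$ of them have $|I|=2^{-h}|I_a|$.

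The function $\theta_W'$ has mean zero on $J_W$. Expanding it in dyadic martingale differences gives
$$\theta_W'1_IDx=\sum_{j\ge1}d_{a,I,j},\qquad\|d_{a,I,j}\|_{L_2}^2\lesssim4^{-j}\frac{|I|}\ell\lesssim4^{-j}2^{-h}N_a.$$
If $J_W\times I\in\mathcal X_n$, then $d_{a,I,j}$ has mean zero on this cell and is a constant multiple of $Dx$ on each cell of $\mathcal X_{n+j}$. Distinct pairs $(a,I)$ give distinct cells.

For fixed $h$ and $j$, apply Lemma 8(a) to $(\mathcal X_n)$ with $e=Dx$ and $K=1$. Using (12) in both indices, we get
$$\sum_a\frac{[\langle V,A_a\rangle]^2}{N_a}\lesssim\sum_{h,j}2^{(h+j)/2}\,4^{-j}2^{-h}\,j\,\Lambda^2\lesssim\Lambda^2.$$

**Step 5: the second term.** For any field $Y=(Y_1,Y_2)$, Cauchy–Schwarz gives
$$\frac{\langle Y,A_a\rangle^2}{N_a}\le\ell\int_{\Pi_a}\Big|\int\theta_W'Y_1\,dx\Big|^2ds.$$
For a fixed window, the intervals $\Pi_a$ are disjoint. The functions $\sqrt\ell\,\theta_W'$ are the $L_2$-normalized dyadic dilates and lattice translates of one smooth, compactly supported function of mean zero. By the standard almost-orthogonality estimate, they satisfy Bessel's inequality up to a constant.

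Hence $\sum_a\langle Y,A_a\rangle^2/N_a\lesssim\|Y\|_{L_2}^2$. Lemma 8(b) gives
$$\sum_a\frac{[\langle P_{n_a}V,A_a\rangle]^2}{N_a}\lesssim\Lambda^2.$$

**Step 6: the third term.** For a zone $Z$ of $a$ with radius $\sigma$, put $h=\lceil\log_2(|I_a|/\sigma)\rceil$. Then $\sigma/\ell\lesssim2^{-h}N_a$.

By (20), the cells of $\mathcal P_{n_a+h+2}$ meeting $J_W\times Z^*$ have height at most $\sigma/4$. By (19), they are proper descendants of the zone cells. So for $j\ge0$, the set $J_W\times Z^*$ is a union of cells of $\mathcal P_{n_a+h+2+j}$, each of width at most $2^{-j}\ell$ and height at most $2^{-j}\sigma$.

Apply Lemma 5(a),(c) and take successive differences of the approximants. This gives
$$B_{a,Z}=\sum_{j\ge0}d_{a,Z,j},\qquad d_{a,Z,j}\in\mathcal H_{n_a+h+2+j},\qquad\|d_{a,Z,j}\|_{L_2}^2\lesssim2^{-h-j}N_a,$$
where every term vanishes outside $J_W\times Z^*$.

We claim that for fixed $n_a=n$ and fixed $h$, the sets $J_W\times Z^*$ have overlap at most $2(h+2)$. Fix a point. Each window contributes at most one zone and two bumps at that point. The corresponding zone cells lie on one branch of the tree. They lie inside its $\mathcal P_n$-cell and strictly contain its $\mathcal P_{n+h+2}$-cell. By $(*)$, both sides are bisected between any two of them. So if one lies in a cell of $\mathcal P_m$, the next lies in a cell of $\mathcal P_{m+1}$. There are therefore at most $h+2$ of them, which proves the claim.

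Lemma 8(a) and (12) now give
$$\sum_{a,Z}\frac{[\langle V-P_{n_a}V,B_{a,Z}\rangle]^2}{N_a}\lesssim\sum_{h,j}2^{j/2}\,2^{-h-j}(h+2)(h+2+j)\,\Lambda^2\lesssim\Lambda^2.$$
Together with (21) and Steps 4 and 5, this proves the proposition. ∎

## 7. Proofs of the main results

### Proof of Theorem 3

Pass to the coordinates of §2. Each $\mu_i$ is represented by the $L_2$ field $\mathbb E\varepsilon_iV_\varepsilon$, and
$$\langle V_\varepsilon,D\varphi_a\rangle=\sum_i\varepsilon_i\mu_i(\varphi_a).$$
Apply Proposition 7, then Khintchine's inequality with exponent $\frac13$, then Proposition 9:
$$\sum_i\|\mu_i\|_w^2\lesssim\sum_a\frac{\sum_i\mu_i(\varphi_a)^2}{N_a}\lesssim\sum_a\frac{[\langle V_\varepsilon,D\varphi_a\rangle]^2}{N_a}\lesssim\iint(\mathbb E|V_\varepsilon|)^2.$$
By (2), this is the assertion. ∎

### Proof of Theorem 1

We return to the original plane. Let $B_\varepsilon$ be compactly supported finite $\mathbb R^2$-valued measures with $-\operatorname{div}B_\varepsilon=\sum_i\varepsilon_i\mu_i$. We claim that for every $f\in C^1(\mathbb R^2;\mathbb R^n)$,
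$$\sum_i\mu_i(f_i)\lesssim\mathbb E\int|\nabla f|\,d|B_\varepsilon|,\qquad\text{where }|\nabla f|^2=\sum_i|\nabla f_i|^2.\tag{22}$$

By mollification we may assume the $B_\varepsilon$ are smooth. We may also assume $f$ has compact support. Put $b=\mathbb E|B_\varepsilon|$ and $\lambda=|\nabla f|+\delta$, where $\delta>0$. Choose a smooth $w$, constant outside a compact set, with $b/\lambda<w<b/\lambda+\delta$. By Theorem 3,
$$\sum_i\mu_i(f_i)\lesssim\Big(\int\frac{b^2}w\Big)^{1/2}\Big(\int w|\nabla f|^2\Big)^{1/2}\le\int b\lambda+\delta\int|\nabla f|^2.$$
Letting $\delta\to0$ proves (22).

*The plane.* We may assume the $\mu_i$ are finitely supported and $f$ is smooth. Then $|\nabla f|\le\sqrt2$. The segments of an optimal transport plan give a measure $B_\varepsilon$ of total variation at most $\|\sum_i\varepsilon_i\mu_i\|$. So (22) gives (1).

*Planar graphs.* Discard loops and all but the shortest of any parallel edges. Draw the graph with non-crossing straight edges, using Fáry's theorem. Extend $f$ from the vertices to a smooth map on $\mathbb R^2$ with two properties:

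* it is constant near each vertex;
* near each edge $uv$, it depends only on the coordinate along the edge, and it runs monotonically along the segment $[f(u),f(v)]$.

The integral of $|\nabla f|$ along the drawn edge is then $|f(u)-f(v)|$, which is at most the edge's prescribed length. Let $B_\varepsilon$ be a minimum-cost flow for $\sum_i\varepsilon_i\mu_i$, placed on the drawn edges. Then $\int|\nabla f|\,d|B_\varepsilon|\le\|\sum_i\varepsilon_i\mu_i\|$, and (22) again gives (1).

*Cotype.* Take $f_i=a_ig_i$, where $g_i$ is a 1-Lipschitz function norming $\mu_i$ and $\sum_ia_i^2=1$. Optimizing over $(a_i)$ gives the cotype inequality. ∎

### Proof of Corollary 2

(a) Mendel and Naor [MN] proved the following for a Banach space of cotype 2. There is a constant $\Gamma$ such that, for every $n$, some even $m=O(n^{5/2})$ satisfies
$$\sum_{j=1}^n\mathbb E\|\phi(z+\tfrac m2e_j)-\phi(z)\|^2\le\Gamma^2m^2\,\mathbb E\|\phi(z+\eta)-\phi(z)\|^2$$
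for all maps $\phi$ from $\mathbb Z_m^n$ into the space. Here $z$ is uniform in $\mathbb Z_m^n$ and $\eta$ is uniform in $\{-1,0,1\}^n$.

So $\mathbb Z_m^n$ with its $\ell_\infty$ metric needs distortion $\gtrsim\sqrt n$ in $\mathcal F(\mathbb R^2)$, and hence in $\mathcal P_1(\mathbb R^2)$. It has $N=m^n$ points, which gives the stated bound.

(b) It suffices to treat functionals that vanish on constants, with the norm dual to $\sup|\nabla u|$. By Hahn–Banach, each $\sum_i\varepsilon_i\mu_i$ is represented by a vector measure $B_\varepsilon$ on the square with the same norm. Apply (22) with $f_i=a_ig_i$, where the $g_i$ nearly norm the $\mu_i$ and are extended to $C^1$ functions on the plane.

(c) Let $T:\mathcal F(\mathbb R^2)\to\ell_2^n$ have norm 1, and let $f$ be the corresponding 1-Lipschitz map. By (1), the functional $\sum_i\varepsilon_i\mu_i\mapsto\sum_i\mu_i(f_i)$ extends to $L_1(\{\pm1\}^n;\mathcal F(\mathbb R^2))$ with norm at most $C$. So there are $C$-Lipschitz functions $F_\varepsilon$ with $f_i=\mathbb E\varepsilon_iF_\varepsilon$. Bessel's inequality gives
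$$\|T\mu\|^2\le\mathbb E\,\mu(F_\varepsilon)^2.$$
Thus $T$ has 2-summing norm at most $C$, independently of $n$. Hence every bounded operator into $\ell_2$ is 2-summing. By Maurey's theorem [DJT, Corollary 11.16], every 2-summing operator on a space of cotype 2 is 1-summing. ∎
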